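\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\mult}{mult}

\title{Low Degree Factors of Supersparse Polynomials\\ over Small Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a finite field $\F_q$ and a constant $d$. We give a deterministic algorithm that, given an $n$-variate polynomial $f$ over $\F_q$ with $s$ monomials and degree $D$, lists all irreducible factors of $f$ of degree at most $d$ with their multiplicities. Its running time is polynomial in $n$ and $\log D$ and quasipolynomial in $s$, so the degree may be exponential in the input size. For linear factors it runs in polynomial time.

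The algorithm rests on a structure theorem: apart from the variables, the irreducible factors of $f$ of degree at most $d$ span a space of dimension $(\log s)^{O(1)}$, whatever the degree and the number of variables of $f$. We also show that sparsity matters. For circuits of exponential degree over $\F_q$, deciding whether there is a linear factor is NP-hard, and under the Exponential Time Hypothesis it takes superpolynomial time already at depth four.
\end{abstract}

\section{Introduction}

Kaltofen \cite{Kal89} showed that algebraic circuits can be factored efficiently with the help of randomness, and much recent work aims to remove the randomness for restricted circuits. Kumar, Ramanathan and Saptharishi \cite{KRS24}, building on a divisibility test of Forbes \cite{For15}, computed the constant degree factors of a sparse polynomial over $\Q$ in deterministic quasipolynomial time, and those of a constant depth circuit in subexponential time; see also \cite{DST24}. Constant depth circuits over $\Q$ can now be factored completely in subexponential time \cite{BKRSS25,BKRRSS26a}, and the problem reduces to whitebox identity testing \cite{BKRRSS26b}. For sparse polynomials there are faster algorithms when the input, or the factor sought, has bounded individual degree \cite{BSV20,CS26,BKRS26}.

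All these algorithms spend time at least polynomial in the degree $D$ of the input. But a sparse polynomial is written down with about $sn\log D$ bits, and a factor of constant degree has a short description too. One would therefore like a running time polynomial in $\log D$. Polynomials whose size is measured in this way are called \emph{supersparse} or \emph{lacunary}.

Over number fields this question has a long history. Cucker, Koiran and Smale \cite{CKS99} found integer roots, and Lenstra \cite{Len99} found all low degree factors of univariates. Kaltofen and Koiran \cite{KK06} and Avenda\~no, Krick and Sombra \cite{AKS07} extended this to a fixed number of variables. Chattopadhyay, Grenet, Koiran, Portier and Strozecki \cite{CGKPS21} and Grenet \cite{Gre16} replaced heights by Wronskians, and obtained partial results in positive characteristic as well, provided the characteristic is large compared with the degree of the input.

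These works rely on \emph{gap theorems}: if the exponents of $f$ fall into clusters that are far apart, then a low degree factor, outside a list of exceptional types, divides each cluster. In small characteristic this is false, as
\[
  (1+x+y)^{p^k}=1+x^{p^k}+y^{p^k}
\]
shows. The same example has exponential multiplicity. The known results for finite fields of small characteristic are largely negative. Detecting a root is NP-hard when the field is part of the input \cite{KS99,BCR16}, and divisibility of one supersparse polynomial by another is coNP-hard \cite{CQHFG26}. Moreover, an $s$-term polynomial can have $q^{s-1}$ roots in $\F_q((t))$ \cite{Poo98}, which leaves room for exponentially many factors.

These results do not cover constant degree factors over a fixed field such as $\F_2$. There are $q^{\Theta(n^d)}$ possible factors of degree $d$. As far as we know, no subexponential algorithm for finding the true ones was known, even with randomness and even for $d=1$.

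\subsection{Our Results}

Throughout, $q$ is a fixed power of a prime $p$ and $d\ge1$ is a constant. Implied constants depend only on $q$ and $d$. We assume $n,s,D\geq2$, and put
\[
  c_d=5\cdot 2^{d-1}-d-3,\qquad\text{so that } c_1=1,\ c_2=5,\ c_3=14,\dots
\]

\begin{theorem}[Low degree factors of supersparse polynomials]\label{thm:main}
There is a deterministic algorithm that, given a non-zero $f\in\F_q[x_1,\dots,x_n]$ with at most $s$ monomials and degree at most $D$, lists all irreducible factors of $f$ of degree at most $d$, with their multiplicities, in time
\[
  \poly(n,\log D)\cdot 2^{O((\log s)^{c_d})}.
\]
In particular, it finds the linear factors in time $\poly(s,n,\log D)$.
\end{theorem}

It is not clear beforehand that the output is short enough to be written in this time. That follows from our main structural result, in which neither $n$ nor $D$ appears.

\begin{theorem}[Low degree factors span a small space]\label{thm:rank}
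Let $f\in\F_q[x_1,\dots,x_n]$ be non-zero, with at most $s$ monomials. Its irreducible factors of degree at most $d$, other than scalar multiples of variables, span an $\F_q$-space of dimension $O((\log s)^{c_d})$.
\end{theorem}

For $d=1$ this is tight up to the constant, as $\prod_{i\le \log s}(1+x_i)$ shows. The second ingredient is a divisibility test that can handle exponential multiplicities.

\begin{theorem}[Divisibility by large powers]\label{thm:div}
Given $f$ as in Theorem~\ref{thm:main}, a non-zero $g$ of degree at most $d$, and an integer $e\ge1$, one can decide whether $g^e$ divides $f$ in deterministic time $\poly(s,n,\log D,\log e)$.
\end{theorem}

Sparse polynomials are circuits of depth two. The polynomial time algorithm for linear factors is unlikely to extend much further.

\begin{theorem}[Hardness at larger depth]\label{thm:hard}
Consider the problem of deciding whether a non-zero polynomial over $\F_q$ has a factor of degree one.
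\begin{enumerate}
\item It is NP-hard when the polynomial is given by an algebraic circuit.
\item Suppose the polynomial is given as a sum of products of supersparse polynomials, of total bit size $S$. Under the Exponential Time Hypothesis, for no $\varepsilon>0$ can the problem be solved in time $S^{(\log S)^{1-\varepsilon}}$.
\end{enumerate}
\end{theorem}

These results fall short of the central goal of the area, which is to factor sparse polynomials completely in deterministic polynomial time. We only find factors of constant degree, and for $d\ge2$ our dependence on $s$ is quasipolynomial.

\subsection*{Field dependence of our results}

The theorems hold over every fixed finite field, with no relation required between $p$ and $d$ or $D$. Some restriction on $q$ and $d$ is necessary: the binomial $x^{q^d}-x$ has at least $q^d/d$ irreducible factors of degree at most $d$.

\subsection{Proof Overview}

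\paragraph{Testing divisibility.}
In characteristic $p$, a polynomial can be split according to the last digits of its exponents, and divisibility by a Frobenius power can be checked piece by piece. This replaces the question ``does $g^e$ divide $f$?'' by several questions in which $e$ and the exponents are smaller by a constant factor. The device is the Cartier operator, familiar from the theory of automatic sequences \cite{Chr79,Der07} and of test ideals \cite{BMS08}. With many variables the number of questions could grow exponentially. We show that, after multiplication by suitable monomials, they all lie in $s$ spaces of polynomial dimension, so it is enough to keep bases.

\paragraph{Finding the factors.}
Split the variables into $d+1$ blocks. A polynomial of degree $d$ is determined by the $d+1$ restrictions that set one block to zero. We compute candidate restrictions recursively, glue them, and prune with the divisibility test. Theorem~\ref{thm:rank} keeps the lists short.

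\paragraph{The structure theorem.}
At a point $P$ with non-zero coordinates, the factors of $f$ that vanish at $P$ have at most $\log s$ independent gradients. This is a variant of the known fact that a shifted sparse polynomial has a monomial of small support \cite{For15}. The difficulty is that many factors need not have a common zero at which they meet transversally.

We get around this with a random line over a field of constant size. A typical factor $g$ has $\deg g$ distinct zeros on the line. Its gradient has degree less than $\deg g$, so the gradient at \emph{any} point of the line is a combination of the gradients at these zeros. Only constantly many points of the line can be zeros of polynomials of degree at most $d$. Hence most gradients, taken at one common point, lie in a space of dimension $O(\log s)$.

Gradients do not see $p$-th powers, so we repeat the argument for Hasse derivatives of orders $1,2,\dots,d$. Mixed derivatives are controlled by those of lower order. For pure derivatives, whose order is a power of $p$, we use Chevalley's theorem to find a restriction that preserves sparsity and removes all the other terms.

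\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:div} proves Theorem~\ref{thm:div}. Section~\ref{sec:alg} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:rank}, which is proved in Section~\ref{sec:rank}. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}, and Section~\ref{sec:open} lists open problems.

\section{Notation and preliminaries}\label{sec:prelim}

Logarithms are to base two unless indicated. We write $\x=(x_1,\dots,x_n)$, and $\supp(f)$ for the set of exponent vectors of $f$. Both $|\cdot|$ on multi-indices and $\|\cdot\|$ on real vectors denote the $\ell_1$ norm. The \emph{lowest form} of a non-zero polynomial is its non-zero homogeneous component of least degree. The lowest form of a product is the product of the lowest forms.

\subsection{Hasse derivatives}

The Hasse derivatives of $g$ are defined by $g(\x+\z)=\sum_a\partial^{(a)}g(\x)\,\z^a$. They extend to rational functions and satisfy
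\[
 \partial^{(a)}(gh)=\sum_{b+c=a}\partial^{(b)}g\cdot\partial^{(c)}h,
 \qquad
 \partial^{(b)}\partial^{(c)}=\binom{b+c}{b}\partial^{(b+c)},
\]
where $\binom ab=\prod_i\binom{a_i}{b_i}$. Call a multi-index \emph{pure} if it has exactly one non-zero entry and that entry is $p^j$ for some $j\ge0$.

\begin{observation}\label{obs:pure}
If $a\neq0$ is not pure, then $a=b+c$ with $b,c\ne0$ and $\binom ab\not\equiv0\pmod p$.
\end{observation}
\begin{proof}
If $a$ has at least two non-zero entries, let $b$ keep just one of them. Otherwise its only non-zero entry is an integer $e$ that is not a power of $p$. Let $b$ have, in the same position, the largest power of $p$ dividing $e$, and apply Lucas' theorem.
\end{proof}

\subsection{Zeros of polynomials}

We use the Schwartz--Zippel lemma: a non-zero polynomial of degree $\delta$, evaluated at independent uniform elements of sets of size at least $N$, vanishes with probability at most $\delta/N$. We also need the following two facts. Here $\mult(F,P)$ is the degree of the lowest form of $F(P+\z)$.

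\begin{lemma}[Schwartz--Zippel with multiplicities \cite{DKSS13}]\label{lem:sz}
Let $F$ be a non-zero $n$-variate polynomial over a field, and let $A$ be a finite non-empty subset of the field. The average of $\mult(F,P)$ over $P\in A^n$ is at most $\deg F/|A|$.
\end{lemma}

\begin{theorem}[Chevalley; see {\cite[Chapter 6]{LN97}}]\label{thm:chev}
Polynomials over $\F_p$ without constant terms, whose degrees add up to less than the number of variables, have a common zero over $\F_p$ other than the origin.
\end{theorem}

\subsection{Restrictions of sparse polynomials}

Setting variables to zero may kill a polynomial. The following substitute avoids this.

\begin{observation}\label{obs:least}
For non-zero $F(\bu,\y)$, let $F_*(\bu)$ be the coefficient of the lexicographically least monomial in $\y$ that occurs in $F$. If $G$ divides $F$ and $G(\bu,\mathbf 0)\neq0$, then $G(\bu,\mathbf 0)$ divides $F_*$.
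\end{observation}
\begin{proof}
The map $F\mapsto F_*$ is multiplicative, and $G_*=G(\bu,\mathbf 0)$.
\end{proof}

The next lemma is proved by the usual partial derivative argument (compare \cite{For15}), and holds in every characteristic.

\begin{lemma}[Lowest forms of sparse polynomials]\label{lem:lowest}
Let $F(u_1,\dots,u_K)\ne0$ be a linear combination of at most $s$ products $(1+\bu)^\alpha=\prod_j(1+u_j)^{\alpha_j}$. If the lowest form $H$ of $F$ is divisible by $K$ linearly independent linear forms, then $s\ge2^K$.
\end{lemma}
\begin{proof}
We may enlarge the field so that it is infinite. Let $\partial H$ be the span of all Hasse derivatives of $H$.

Since $(1+\bu)^a\partial^{(a)}(1+\bu)^\alpha=\binom\alpha a(1+\bu)^\alpha$, all the polynomials $F_a=(1+\bu)^a\partial^{(a)}F$ lie in one space of dimension at most $s$. If $\partial^{(a)}H\ne0$, it is the lowest form of $F_a$. Polynomials with linearly independent lowest forms are linearly independent. Hence $\dim\partial H\le s$.

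The space $\partial H$ is the span of the translates of $H$, so its dimension is unchanged by an invertible linear change of variables. We may thus assume that $u_1\cdots u_K$ divides $H$. Let $\bu^b$ be the lexicographically largest monomial of $H$; every $b_j$ is positive. For $I\subseteq[K]$, let $b_I$ agree with $b$ on $I$ and vanish elsewhere. As $\binom b{b_I}=1$, the largest monomial of $\partial^{(b_I)}H$ is $\bu^{b-b_I}$. These $2^K$ monomials are distinct, so $\dim\partial H\ge2^K$.
\end{proof}

\section{Testing divisibility by large powers}\label{sec:div}

We work in the Laurent ring $\cR=\F_q[x_1^{\pm1},\dots,x_n^{\pm1}]$. This is enough: $g^e$ divides $f$ in $\F_q[\x]$ exactly when it does so in $\cR$ and, for each $i$, the least exponent of $x_i$ in $f$ is at least $e$ times the least exponent of $x_i$ in $g$.

Put $B=q^2\ge4$. For $r\in\{0,\dots,B-1\}^n$, let $\Lambda_r$ be the $\F_q$-linear map on $\cR$ that sends $\x^{B\mu+r}$ to $\x^\mu$ and kills monomials in other residue classes modulo $B$. Since $c^B=c$ for $c\in\F_q$,
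\begin{equation}\label{eq:cartier}
  h=\sum_r\x^r\Lambda_r(h)^B,\qquad \Lambda_r(v^Bh)=v\,\Lambda_r(h)\qquad(h,v\in\cR).
\end{equation}
For $j\ge0$ and $\beta\in\supp(f)$, define
\[
 \Omega(j,\beta)=\Bigl\{\mu\in\Z^n:\ \Bigl\|\mu-\frac{\alpha-\beta}{B^j}\Bigr\|\le3d\ \text{ for some }\alpha\in\supp(f)\Bigr\}.
\]
At stage $j$ the algorithm holds, for each $\beta\in\supp(f)$, a list $\cL_{j,\beta}$ of Laurent polynomials supported in $\Omega(j,\beta)$. All lists start empty.

\paragraph{Algorithm 1: deciding whether $g^e$ divides $f$ in $\cR$.}
\begin{enumerate}
\item Let $J$ be least with $B^J\ge\max(2D,e)$, and let $e_j=\lceil e/B^j\rceil$. Choose any $\beta\in\supp(f)$ and put $\x^{-\beta}f$ in $\cL_{0,\beta}$.
\item For $j=0,\dots,J-1$, set $k=Be_{j+1}-e_j\in\{0,\dots,B-1\}$ and do the following.
\begin{enumerate}
\item For each $h$ in a list of stage $j$, expand $g^kh$ and compute the non-zero polynomials $h'=\Lambda_r(g^kh)$.
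\item For each such $h'$, choose $\mu_0\in\supp(h')$, find $\beta'$ with $\supp(\x^{-\mu_0}h')\subseteq\Omega(j+1,\beta')$, and add $\x^{-\mu_0}h'$ to $\cL_{j+1,\beta'}$.
\item Replace each list of stage $j+1$ by a basis of its $\F_q$-span.
\end{enumerate}
\item Accept if and only if $g$ divides every member of every list of stage $J$.
\end{enumerate}

\subsection{Proof of correctness}

\begin{lemma}[Descent]\label{lem:descent}
Let $e'=\lceil e/B\rceil$ and $k=Be'-e$. Then $g^e$ divides $h$ in $\cR$ if and only if $g^{e'}$ divides $\Lambda_r(g^kh)$ for every $r$.
\end{lemma}
\begin{proof}
We have $g^e\mid h$ if and only if $(g^{e'})^B\mid g^kh$. The second identity in \eqref{eq:cartier} gives the forward implication, and the first gives the converse.
\end{proof}

\begin{lemma}[Recentering]\label{lem:center}
A suitable $\beta'$ always exists in Step 2(b).
\end{lemma}
\begin{proof}
Let $h$ be supported in $\Omega(j,\beta)$. Each $\mu'\in\supp(h')$ satisfies $B\mu'+r=\mu+\kappa$ with $\mu\in\supp(h)$ and $\kappa\in\supp(g^k)$. Here $\|\kappa\|\le d(B-1)$. So for some $\alpha=\alpha(\mu')\in\supp(f)$,
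\[
 \Bigl\|\mu'+\frac rB-\frac{\alpha-\beta}{B^{j+1}}\Bigr\|\le\frac{3d+d(B-1)}{B}\le\frac{3d}2 .
\]
Take $\beta'=\alpha(\mu_0)$. The estimates for $\mu'$ and $\mu_0$ together give $\|\mu'-\mu_0-(\alpha-\beta')/B^{j+1}\|\le3d$.
\end{proof}

We claim that, for every $j$, $g^e$ divides $f$ in $\cR$ if and only if $g^{e_j}$ divides all members of all lists of stage $j$. This is clear for $j=0$. The inductive step is Lemma~\ref{lem:descent}, because $e_{j+1}=\lceil e_j/B\rceil$, monomials are units of $\cR$, and the multiples of $g^{e_{j+1}}$ form a linear space. Since $e_J=1$, the algorithm is correct.

\subsection{Running time analysis}

Two integer points in an $\ell_1$ ball of radius $3d$ differ by a vector of norm at most $6d$. So $|\Omega(j,\beta)|\le s(2n+1)^{6d}$. This bounds both the length of each list after Step 2(c) and the number of terms of its members. There are at most $s$ lists per stage, $g^k$ has at most $(n+1)^{dB}$ terms, and all exponents have $O(\log D)$ bits. Step 2(a) only visits residues $r$ that occur in $g^kh$. Each of the $O(\log D+\log e)$ stages thus takes polynomial time.

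In Step 3 all exponents have norm at most $3d+1$, because $B^J\geq 2D$. If a list member $h$ equals $gv$, the Newton polytope of $h$ is the Minkowski sum of those of $g$ and $v$. So the exponents of $v$ have norm at most $4d+1$, and the existence of $v$ is a linear system of size $n^{O(d)}$. This proves Theorem~\ref{thm:div}.

\section{Computing all low degree factors}\label{sec:alg}

For $U\subseteq[n]$, let $g|_U$ be obtained from $g$ by setting the variables outside $U$ to zero. Let $f_U\in\F_q[\x_U]$ be the coefficient in $f$ of the lexicographically least monomial in the variables outside $U$ that occurs in $f$. It is non-zero and has at most $s$ terms.

\paragraph{Algorithm 2: computing a list $L(U)$.}
\begin{enumerate}
\item If $|U|\le d$, take as candidates all polynomials in $\F_q[\x_U]$ of degree at most $d$.
\item Otherwise, split $U$ into parts $U_0,\dots,U_d$ whose sizes differ by at most one, and compute each $L(U\setminus U_j)$ recursively. Every tuple $(g_0,\dots,g_d)\in\prod_jL(U\setminus U_j)$ gives a candidate of degree at most $d$, as follows. Its coefficient at a monomial $m$ is the coefficient of $m$ in $g_j$, for the least $j$ such that $m$ has no variable from $U_j$.
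\item Let $L(U)$ consist of $0$ and the distinct non-zero candidates that divide $f_U$, tested using Theorem~\ref{thm:div}.
\end{enumerate}

\subsection{Proof of correctness}

\begin{lemma}\label{lem:list}
If $g$ divides $f$ and $\deg g\le d$, then $g|_U\in L(U)$.
\end{lemma}
\begin{proof}
We use induction on $|U|$. If $|U|\le d$, then $g|_U$ is a candidate. Otherwise, each monomial of degree at most $d$ misses one of the $d+1$ parts, so $g|_U$ is the candidate given by the tuple $(g|_{U\setminus U_j})_j$. By Observation~\ref{obs:least}, $g|_U$ is zero or divides $f_U$, so it is kept.
\end{proof}

As $f_{[n]}=f$, the non-zero members of $L([n])$ are exactly the divisors of $f$ of degree at most $d$. The irreducible ones are the non-constant members that are not products of two non-constant members. We keep one from each class of scalar multiples, and find its multiplicity by binary search over $1\le e\le D$ using Theorem~\ref{thm:div}.

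\subsection{Running time analysis}

By Theorem~\ref{thm:rank}, each $f_U$ has at most $N=n+q^{O((\log s)^{c_d})}$ irreducible factors of degree at most $d$, up to scalars. A divisor of degree at most $d$ is a scalar times at most $d$ of them, so $|L(U)|\le1+q(N+1)^d$. Each call therefore tests $N^{O(1)}$ candidates.

When $|U|>d$, every part has size at least $|U|/(2d+2)$. The recursion thus has depth $O(\log n)$ and makes $n^{O(1)}$ calls. The total time is $\poly(N,s,n,\log D)$, which proves Theorem~\ref{thm:main}.

\section{Proof of the structure theorem}\label{sec:rank}

Let $\cG$ contain one representative, up to scalars, of each irreducible factor of $f$ of degree at most $d$ that is not a scalar multiple of a variable. For a multi-index $a$ and an integer $e\geq0$, put
\[
 v_a=(\partial^{(a)}g)_{g\in\cG},\qquad V_e=\spn_{\F_q(\x)}\{v_a:|a|\le e\},\qquad r_e=\dim V_e .
\]
Then $r_0\le1$. Evaluating a polynomial matrix cannot increase its rank, and $(\partial^{(a)}g(\mathbf 0))_{g,\,|a|\le d}$ is the coefficient matrix of $\cG$. So
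\begin{equation}\label{eq:span}
 \dim\spn_{\F_q}\cG\le r_d .
\end{equation}

We bound $r_e$ in terms of $r_{e-1}$. Fix $1\le e\le d$, and let $K=\lfloor\log s\rfloor+1$. For $g\in\cG$ and $P\in\overline{\F}_q^{\,n}$, write
\[
 T_{g,P}(\z)=\sum_{1\le|a|\le e}\partial^{(a)}g(P)\,\z^a=A_{g,P}(\z)+M_{g,P}(\z).
\]
Here $A_{g,P}$ collects the terms for which $a$ is pure and $|a|=e$, and $M_{g,P}$ collects the rest. Spans of these polynomials are taken over $\overline{\F}_q$. Define
\[
 \rho=\begin{cases}0&\text{if }e=1,\\ r_{e-1}+r_{e-1}^2&\text{if }e\ge2.\end{cases}
\]

\subsection{Mixed derivatives}

\begin{lemma}\label{lem:mixed}
At every point $P$, the polynomials $M_{g,P}$ with $g\in\cG$ span a space of dimension at most $\rho$.
\end{lemma}
\begin{proof}
For $e=1$ they are all zero. Let $e\geq2$. Since evaluation does not increase rank, it suffices to show that $V_{e-1}$, together with the $v_a$ for non-pure $a$ with $|a|=e$, spans a space of dimension at most $\rho$.

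Choose a set $C$ of $r_{e-1}$ multi-indices such that, for each $k\le e-1$, the vectors $v_c$ with $c\in C$ and $|c|\le k$ form a basis of $V_k$. Suppose $|c|\le e-1$ and $|b|+|c|\le e$. Write $v_c=\sum\lambda_{c'}v_{c'}$, summed over $c'\in C$ with $|c'|\le|c|$. The product rule gives
\begin{equation}\label{eq:leibniz}
 \partial^{(b)}v_c\equiv\sum\lambda_{c'}\,\partial^{(b)}v_{c'}\pmod{V_{e-1}},
\end{equation}
because every other term is a multiple of some $v_{b''+c'}$ with $|b''|<|b|$.

Now let $a$ be non-pure with $|a|=e$. By Observation~\ref{obs:pure}, $v_a$ is a scalar multiple of $\partial^{(b)}v_c$, where $b+c=a$ and $|b|,|c|\le e-1$. Apply \eqref{eq:leibniz}, use $\partial^{(b)}v_{c'}=\partial^{(c')}v_b$, and apply \eqref{eq:leibniz} again to each $\partial^{(c')}v_b$. This shows that, modulo $V_{e-1}$, the vector $v_a$ lies in the span of the $r_{e-1}^2$ vectors $\partial^{(c')}v_{b'}$ with $b',c'\in C$.
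\end{proof}

\subsection{Factors through a common point}

Let $W_P=\spn\{T_{g,P}:g\in\cG,\ g(P)=0\}$. The next lemma is the only place in this section where sparsity is used.

\begin{lemma}\label{lem:local}
Let $E\supseteq\F_q$ be a field of order $p^\nu$ and let $P\in(E^*)^n$. Then $\dim W_P\le\rho+Kb$, where
\[
 b=1+(p-1)\,e\,\nu\,\rho\,(K+1)^e .
\]
\end{lemma}
\begin{proof}
In this proof $g$ ranges over the members of $\cG$ that vanish at $P$. If $e$ is not a power of $p$, then $A_{g,P}=0$ and Lemma~\ref{lem:mixed} suffices. Otherwise, since $E$ is perfect, $A_{g,P}=\ell_g^{\,e}$ for a linear form $\ell_g$ over $E$. The $A_{g,P}$ and the $\ell_g$ span spaces of equal dimension. By Lemma~\ref{lem:mixed}, it is enough to show that this dimension is less than $Kb$.

Suppose not. Then there is a set $J$ of $Kb$ coordinates such that the restrictions of the $\ell_g$ to $E^J$ span all linear forms on $E^J$. Split $J$ into blocks $J_1,\dots,J_K$ of size $b$. For $I\subseteq[n]$, let $P_I$ agree with $P$ on $I$ and vanish elsewhere.

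\medskip\noindent\emph{Step 1: removing the mixed terms.}
We construct non-empty sets $I_j\subseteq J_j$ such that, for $j=0,\dots,K$ and all $g$,
\begin{equation}\label{eq:iso}
 M_{g,P}(u_1P_{I_1}+\dots+u_jP_{I_j})=0\quad\text{as a polynomial in }u_1,\dots,u_j .
\end{equation}
For $j=0$ this holds because $M_{g,P}$ has no constant term. Suppose it holds for $j-1$. Choose a basis of the span of the $M_{g,P}$ from among them; it has at most $\rho$ members. Introduce unknowns $w_i$ for $i\in J_j$, and for each basis member $M$ expand
\[
 M\Bigl(u_1P_{I_1}+\dots+u_{j-1}P_{I_{j-1}}+u_j\sum_{i\in J_j}w_iP_{\{i\}}\Bigr)
\]
in the variables $\bu$. There are at most $(K+1)^e$ coefficients. Each is a polynomial in the $w_i$ over $E$, of degree at most $e$, that vanishes at the origin.

In an $\F_p$-basis of $E$, each coefficient becomes $\nu$ polynomials over $\F_p$. Substitute $w_i=\xi_i^{p-1}$. We get polynomials without constant terms in $b$ variables $\xi_i$, whose degrees add up to at most $b-1$. By Theorem~\ref{thm:chev} they have a common zero $\xi\neq0$ over $\F_p$. The corresponding $w$ is the indicator vector of a non-empty set $I_j$, and this set satisfies \eqref{eq:iso}.

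\medskip\noindent\emph{Step 2: restricting the factors.}
Let $Z(\bu)=\sum_{j\le K}u_jP_{I_j}$ and $\lambda_g(\bu)=\ell_g(Z(\bu))$. By \eqref{eq:iso} and $g(P)=0$,
\[
 g(P+Z(\bu))=\lambda_g(\bu)^e+\text{terms of degree greater than }e .
\]
The vectors $P_{I_j}$ are linearly independent and lie in $E^J$, so the $\lambda_g$ span all linear forms in $\bu$. Pick $g_1,\dots,g_K$ with $\lambda_{g_1},\dots,\lambda_{g_K}$ linearly independent. They are distinct members of $\cG$, so $G=g_1\cdots g_K$ divides $f$. The lowest form of $G(P+Z(\bu))$ is $(\lambda_{g_1}\cdots\lambda_{g_K})^e$.

\medskip\noindent\emph{Step 3: restricting $f$.}
With new variables $y_1,\dots,y_n$, substitute
\[
 x_i\mapsto\begin{cases}P_i(1+u_j)(1+y_i)&\text{if }i\in I_j,\\ P_i(1+y_i)&\text{if }i\text{ lies in no }I_j.\end{cases}
\]
The image $F(\bu,\y)$ of $f$ is non-zero, since at $\bu=\mathbf 0$ the substitution is an invertible affine map. Each monomial of $f$ becomes a product $(1+\bu)^\alpha$ times a polynomial in $\y$. So $F_*(\bu)$ is a non-zero linear combination of at most $s$ such products. By Observation~\ref{obs:least}, it is divisible by $G(P+Z(\bu))$. Lemma~\ref{lem:lowest} now gives $s\ge2^K$, contradicting the choice of $K$.
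\end{proof}

\subsection{Random lines}

Let $Q$ be the least power of $q$ with $Q-1\ge80d^3$. Fix a set $\Theta\subset\F_Q$ of size $20d^2$, and an element $t_0\in\F_Q\setminus\Theta$. Consider the line
\[
 \gamma(t)=\bigl(\sigma_1(t-\tau_1),\dots,\sigma_n(t-\tau_n)\bigr),
\]
where the $\sigma_i\in\F_Q^*$ and $\tau_i\in\Theta$ are uniform and independent. For $t\notin\Theta$, all coordinates of $\gamma(t)$ are non-zero. The point $\gamma(t_0)$ is uniform in $(\F_Q^*)^n$.

Call $g\in\cG$ \emph{good} for $\gamma$ if $g(\gamma(t))$ has exactly $\deg g$ distinct roots in $\overline{\F}_q$, none of them in $\Theta$.

\begin{lemma}\label{lem:line}
Each $g\in\cG$ is good with probability at least $1/2$.
\end{lemma}
\begin{proof}
Let $\delta=\deg g$. For indeterminate vectors $\mathbf a,\mathbf b$, the polynomial $g(\mathbf a+t\mathbf b)$ is irreducible in $\F_q[\mathbf a,\mathbf b,t]$, being the image of $g(\mathbf a)$ under an automorphism. It has degree $\delta$ in $t$, so it is irreducible over $\F_q(\mathbf a,\mathbf b)$. Its derivative at $t=0$ is $\sum_ib_i\,\partial_ig(\mathbf a)$, which is non-zero because $g$ is not a $p$-th power. Hence it is separable in $t$.

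The substitution $a_i=-\sigma_i\tau_i$, $b_i=\sigma_i$ is birational. So the Sylvester determinant of $g(\gamma(t))$ and its derivative, taken with formal degrees $\delta$ and $\delta-1$, is a non-zero polynomial in $\sigma,\tau$. Its degree is at most $4d^2$. Where it does not vanish, $g(\gamma(t))$ has degree $\delta$ and distinct roots. This fails with probability at most $4d^2/|\Theta|$.

It remains to exclude roots in $\Theta$. Fix a monomial $m$ of $g$. No variable divides $g$, so for each $x_i$ in $m$ we can fix a monomial $m_i$ of $g$ that avoids $x_i$. Except with probability $d^2/|\Theta|$, we have $\tau_i\ne\tau_j$ for all $x_i$ in $m$ and all $x_j$ in $m_i$. In that case, for every $\theta\in\Theta$, either $m$ or some $m_i$ contains no variable $x_j$ with $\tau_j=\theta$. Then $g(\gamma(\theta))$ is a non-zero polynomial in $\sigma$, and vanishes with probability at most $d/(Q-1)$.

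The total failure probability is at most $5d^2/|\Theta|+|\Theta|d/(Q-1)\le1/2$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $R$ be the rank over $\F_q(\x)$ of the matrix $(\partial^{(a)}g)$, with rows $g\in\cG$ and columns $1\le|a|\le e$. Then $r_e\le R+1$. We may assume $R\geq1$. Choose a non-singular $R\times R$ submatrix $Y(\x)$; its determinant has degree at most $dR$.

If $Y(P)$ has corank $k$, then constant row operations make $k$ rows vanish at $P$, so $\mult(\det Y,P)\ge k$. By Lemma~\ref{lem:sz}, the expected corank of $Y(\gamma(t_0))$ is at most $dR/(Q-1)\le R/4$. By Lemma~\ref{lem:line}, the expected number of rows of $Y$ whose index is not good is at most $R/2$. So there is a line $\gamma$ for which the good rows of $Y(\gamma(t_0))$ have rank at least $R/4$. For this line,
\begin{equation}\label{eq:lower}
 \dim\spn\{T_{g,\gamma(t_0)}:g\text{ good}\}\ge R/4 .
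\end{equation}

Let $g$ be good, with roots $\theta_1,\dots,\theta_\delta$ on the line, where $\delta=\deg g$. For $|a|\ge1$, the polynomial $\partial^{(a)}g(\gamma(t))$ has degree less than $\delta$. Lagrange interpolation gives scalars $\lambda_j$, independent of $a$, such that
\[
 T_{g,\gamma(t_0)}=\sum_{j=1}^\delta\lambda_j\,T_{g,\gamma(\theta_j)}\ \in\ \sum_{j=1}^\delta W_{\gamma(\theta_j)} .
\]
Each $\theta_j$ lies outside $\Theta$ and has degree at most $d$ over $\F_Q$. There are at most $2Q^d$ such elements in all. Lemma~\ref{lem:local} applies at each corresponding point, with $\nu\le d\log_pQ=O(1)$. Together with \eqref{eq:lower}, this gives
\[
 R\le8Q^d\cdot O\bigl(K+\rho K^{e+1}\bigr).
\]
Since $Q$ is a constant, $r_1=O(K)$, and $r_e=O\bigl((r_{e-1}+1)^2K^{e+1}\bigr)$ for $2\le e\le d$. As $c_1=1$ and $c_e=2c_{e-1}+e+1$, we get $r_d=O(K^{c_d})$. The theorem follows from \eqref{eq:span}.
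\end{proof}

\section{Hardness at larger depth}\label{sec:hard}

The idea is that a circuit can use the Frobenius map to read off the equation of an $\F_q$-hyperplane from a generic point on it.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take a 3-CNF formula on $m\ge2$ variables. Let $C_1,\dots,C_t$ be the following forms in $a_0,\dots,a_m$:
\begin{itemize}
\item $a_i(a_i-a_0)$, for $i=1,\dots,m$;
\item for each clause, the product over its literals of $a_0-a_i$ for a positive literal on variable $i$, and of $a_i$ for a negative one.
\end{itemize}
A common zero $a\ne0$ must have $a_0\neq0$. Scaled so that $a_0=1$, such zeros are exactly the satisfying assignments.

Let $X$ be the $m\times(m+1)$ Moore matrix with entries $x_i^{q^j}$, for $0\le j<m$ and $0\le i\le m$. Let $\Delta_i$ be $(-1)^i$ times the minor that omits column $i$, so that $X\Delta=0$. The $\Delta_i$ are non-zero forms of equal degree, and $\Delta_i$ involves every variable except $x_i$.

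For non-zero $a\in\F_q^{m+1}$, let $\ell_a=\sum_ia_ix_i$ and work in the domain $\F_q[\x]/(\ell_a)$. There $Xa=0$, because its entries are the $\ell_a^{q^j}$. If $a_i\ne0$, the variables other than $x_i$ remain algebraically independent, so $\Delta_i\neq0$ and $X$ has rank $m$. Hence $\Delta=\lambda a$ with $\lambda\ne0$. For every form $C$ it follows that
\begin{equation}\label{eq:moore}
 \ell_a\mid C(\Delta)\iff C(a)=0 .
\end{equation}

Now set
\[
 f=\sum_{j=1}^ty_jz_j\,C_j(\Delta).
\]
The polynomials $\Delta_i(\Delta_i-\Delta_0)$ are non-zero for $i=1,\dots,m$. So $f$ is a bilinear form in $\y,\z$ of rank at least two over $\F_q(\x)$, and is irreducible over that field. A factor of $f$ of degree one therefore lies in $\F_q[\x]$ and divides every $C_j(\Delta)$. These are homogeneous and not all zero, so the factor is some $\ell_a$. By \eqref{eq:moore}, $f$ has a factor of degree one if and only if the formula is satisfiable.

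An $m\times m$ determinant is an entry of an explicit product of $O(m)$ matrices of dimension $\poly(m)$, with entries of degree at most one \cite{MV97}. Together with repeated squaring, this gives a circuit for $f$ of size $\poly(m)$, proving the first part.

For the second part, cut the matrix product into $O(\sqrt m)$ segments of length $O(\sqrt m)$ and expand each segment. This writes $\Delta_i$ as a sum of $m^{O(\sqrt m)}$ products of polynomials, each with $m^{O(\sqrt m)}$ monomials and $O(m)$-bit exponents. The $C_j$ have degree at most three. So $f$ has an expression of the same kind of size $S=m^{O(\sqrt m)}$, which can be constructed in time $m^{O(\sqrt m)}$. Since $(\log S)^{2-\varepsilon}=o(m)$, the assumed algorithm would decide satisfiability in time $2^{o(m)}$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
\item Is the dimension in Theorem~\ref{thm:rank} $O(\log s)$ for every constant $d$? If so, Algorithm 2 already runs in polynomial time.
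\item Can the multilinear factors of a supersparse polynomial over $\F_q$, of any total degree, be found in quasipolynomial time? We do not know a quasipolynomial bound on their number.
\item Theorems~\ref{thm:main} and~\ref{thm:hard} leave depth three open. How hard is it to find the linear factors of a sum of products of powers of linear polynomials, with exponents in binary?
\end{itemize}

\begin{thebibliography}{BKRRSS26b}
\small
\bibitem[AKS07]{AKS07} M.~Avenda\~no, T.~Krick and M.~Sombra. Factoring bivariate sparse (lacunary) polynomials. \emph{J. Complexity} 23, 2007.
\bibitem[BCR16]{BCR16} J.~Bi, Q.~Cheng and J.~M.~Rojas. Sublinear root detection and new hardness results for sparse polynomials over finite fields. \emph{SIAM J. Comput.} 45, 2016.
\bibitem[BKRRSS26a]{BKRRSS26a} S.~Bhattacharjee, M.~Kumar, S.~S.~Rai, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Closure under factorization from a result of Furstenberg. \emph{STOC} 2026.
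\bibitem[BKRRSS26b]{BKRRSS26b} S.~Bhattacharjee, M.~Kumar, S.~S.~Rai, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Deterministic factorization of constant depth circuits from whitebox PIT. arXiv:2611.09035.
\bibitem[BKRS26]{BKRS26} S.~Bhattacharjee, R.~Kothary, S.~S.~Rai and S.~Saraf. Deterministic algorithms for low individual degree factors of sparse polynomials. arXiv:2606.27293.
\bibitem[BKRSS25]{BKRSS25} S.~Bhattacharjee, M.~Kumar, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Deterministic factorization of constant-depth algebraic circuits in subexponential time. \emph{FOCS} 2025.
\bibitem[BMS08]{BMS08} M.~Blickle, M.~Musta\c{t}\u{a} and K.~E.~Smith. Discreteness and rationality of $F$-thresholds. \emph{Michigan Math. J.} 57, 2008.
\bibitem[BSV20]{BSV20} V.~Bhargava, S.~Saraf and I.~Volkovich. Deterministic factorization of sparse polynomials with bounded individual degree. \emph{J. ACM} 67, 2020.
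\bibitem[CGKPS21]{CGKPS21} A.~Chattopadhyay, B.~Grenet, P.~Koiran, N.~Portier and Y.~Strozecki. Computing the multilinear factors of lacunary polynomials without heights. \emph{J. Symbolic Comput.} 104, 2021.
\bibitem[Chr79]{Chr79} G.~Christol. Ensembles presque p\'eriodiques $k$-reconnaissables. \emph{Theoret. Comput. Sci.} 9, 1979.
\bibitem[CKS99]{CKS99} F.~Cucker, P.~Koiran and S.~Smale. A polynomial time algorithm for Diophantine equations in one variable. \emph{J. Symbolic Comput.} 27, 1999.
\bibitem[CQHFG26]{CQHFG26} Y.~Cao, R.~Qiu, Q.-L.~Huang, R.~Feng and X.-S.~Gao. Sparse polynomial divisibility test over finite field is CoNP-hard. arXiv:2606.12130.
\bibitem[CS26]{CS26} A.~Chuyoon and A.~Shpilka. On factorization of sparse polynomials of bounded individual degree. arXiv:2603.07589.
\bibitem[Der07]{Der07} H.~Derksen. A Skolem--Mahler--Lech theorem in positive characteristic and finite automata. \emph{Invent. Math.} 168, 2007.
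\bibitem[DKSS13]{DKSS13} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.} 42, 2013.
\bibitem[DST24]{DST24} P.~Dutta, A.~Sinhababu and T.~Thierauf. Derandomizing multivariate polynomial factoring for low degree factors. \emph{APPROX/RANDOM} 2024.
\bibitem[For15]{For15} M.~A.~Forbes. Deterministic divisibility testing via shifted partial derivatives. \emph{FOCS} 2015.
\bibitem[Gre16]{Gre16} B.~Grenet. Bounded-degree factors of lacunary multivariate polynomials. \emph{J. Symbolic Comput.} 75, 2016.
\bibitem[Kal89]{Kal89} E.~Kaltofen. Factorization of polynomials given by straight-line programs. \emph{Adv. Comput. Res.} 5, 1989.
\bibitem[KK06]{KK06} E.~Kaltofen and P.~Koiran. Finding small degree factors of multivariate supersparse (lacunary) polynomials over algebraic number fields. \emph{ISSAC} 2006.
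\bibitem[KRS24]{KRS24} M.~Kumar, V.~Ramanathan and R.~Saptharishi. Deterministic algorithms for low degree factors of constant depth circuits. \emph{SODA} 2024.
\bibitem[KS99]{KS99} A.~Kipnis and A.~Shamir. Cryptanalysis of the HFE public key cryptosystem by relinearization. \emph{CRYPTO} 1999.
\bibitem[Len99]{Len99} H.~W.~Lenstra, Jr. Finding small degree factors of lacunary polynomials. In \emph{Number Theory in Progress}, de Gruyter, 1999.
\bibitem[LN97]{LN97} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}. Cambridge University Press, second edition, 1997.
\bibitem[MV97]{MV97} M.~Mahajan and V.~Vinay. Determinant: combinatorics, algorithms, and complexity. \emph{Chicago J. Theoret. Comput. Sci.}, 1997.
\bibitem[Poo98]{Poo98} B.~Poonen. Zeros of sparse polynomials over local fields of characteristic $p$. \emph{Math. Res. Lett.} 5, 1998.
\end{thebibliography}

\end{document}
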